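# Singular link concordance implies link homotopy in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that link concordant link maps of a compact polyhedron into a PL manifold are link homotopic in codimension $\ge2$, with no smoothness or immersion hypothesis. The same holds for any prescribed pattern of multiple intersections. Codimension two is optimal in every ambient dimension $\ge3$: we construct infinitely many concordant, pairwise not link homotopic, two-component links of hypersurfaces.

## 1. Introduction and statement of results

Many invariants of link homotopy are also invariants of link concordance, a formally coarser relation which is easier to work with. It is natural to ask when the two relations coincide. In this paper we find the exact codimension in which they do.

Let $X=X_1\sqcup\dots\sqcup X_r$ be a compact polyhedron, where the $X_i$ may be disconnected, and let $Q$ be a PL manifold. A continuous map $X\to Q$ is a *link map* if the images of the $X_i$ are pairwise disjoint. A *link homotopy* is a homotopy through link maps [10]. By a *concordance* between maps $f_0,f_1$ we mean any continuous map $F:X\times I\to Q\times I$ with $F(x,t)=(f_t(x),t)$ for $t=0,1$. It is a *link concordance* if the sets $F(X_i\times I)$ are pairwise disjoint.

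For classical links, Giffen [4] and Goldsmith [5] showed that embedded concordance implies link homotopy, and Lin [8] treated singular concordances. Taniyama [14] proved an analogue for embedded graphs in $\mathbb R^3$. Bartels and Teichner [1] settled the case of surfaces in 4-manifolds.

Two general results are known. Melikhov [9] proved that link concordance implies link homotopy for all polyhedra in codimension $\ge3$. Borodzik, Powell and Teichner [2] reached codimension $2$ for link concordances of closed smooth manifolds that are *immersions*, and deduced the case of link maps of spheres into a sphere. In codimension two this leaves out polyhedra, as well as maps of manifolds that are not homotopic to immersions, such as all maps $\mathbb RP^4\to\mathbb R^6$. We remove these restrictions.

**Theorem 1.1.** *Let $X^n=X_1\sqcup\dots\sqcup X_r$ be a compact polyhedron and $Q^m$ a PL manifold, with $m-n\ge2$. Then link concordant link maps $X\to Q$ are link homotopic.*

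For immersed concordances, [2] also provides a *regular* homotopy, which our method does not.

What happens in codimension one? An example of Sayakhova [13], reported in [9], shows that the implication fails for link maps $S^1\sqcup S^1\sqcup S^2\to S^3$. The case of non-spherical codimension one link maps is raised as a question in [2]. The answer is negative, even for embeddings.

**Theorem 1.2.** *For each $m\ge3$ there are infinitely many smooth embeddings*
$$(S^{m-2}\times S^1)\sqcup(S^{m-2}\times S^1)\hookrightarrow S^m$$
*that are pairwise concordant by smooth embeddings, but pairwise not link homotopic. The same holds for $(S^{m-2}\times S^1)\sqcup S^{m-2}$.*

One can raise the dimension of these examples by adding a ball mapped to a point. So for $m\ge3$ the conclusion of 1.1 holds for all $X^n$ and $Q^m$ **if and only if** $m-n\ge2$. We do not treat codimension less than two when $m\le2$.

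Theorem 1.1 is a special case of the following result, in which the $X_i$ may overlap.

**Theorem 1.3.** *Let $Q^m$ be a PL manifold, $X$ a compact metric space of covering dimension $\le m-2$, and $X_1,\dots,X_r$ closed subsets of $X$. Let $F$ be a concordance between maps $f_0,f_1:X\to Q$. Then there is a homotopy $\Phi_t$ from $f_0$ to $f_1$ such that, for all $t$ and all nonempty $\Lambda\subset\{1,\dots,r\}$,*
$$\bigcap_{i\in\Lambda}F(X_i\times I)=\emptyset\quad\Longrightarrow\quad\bigcap_{i\in\Lambda}\Phi_t(X_i)=\emptyset .$$

Take for the $X_i$ the components of $X$, its simplices, or a finite cover by sets of diameter $<\varepsilon$. This gives the following statements. In codimension $\ge3$ they follow from [9, 1.3–1.5].

**Corollary 1.4.** *Let $X^n$ be a compact polyhedron, $Q^m$ a PL manifold, and $m-n\ge2$.*

*(a) Concordance implies homotopy for $l$-doodles, that is, maps under which no $l$ distinct $X_i$ have a common point (cf. [3]).*

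*(b) The same holds for almost $l$-embeddings, that is, maps under which no $l$ pairwise disjoint simplices of a fixed triangulation have a common point.*

*(c) For any concordance $F$ and $\varepsilon>0$, the ends of $F$ are joined by a homotopy $\Phi_t$ with the following property. If $\Phi_t(x_1)=\dots=\Phi_t(x_l)$, then the sets $F(N_\varepsilon(x_j)\times I)$ have a common point. In particular, if the fibres of $F$ have diameter $<\varepsilon$, those of each $\Phi_t$ have diameter $<3\varepsilon$.*

Here is the idea of the proof of 1.3. Put $n=m-2$. We cut the image of $F$ into handles of indices $0,\dots,n+1$. Codimension two leaves just enough room to place all handles of one index in $Q$ simultaneously, without forbidden intersections (§3). By general position in $X\times I$ (§2), each of these $n+2$ levels receives a map from $X$.

To pass from level $k$ to level $k+1$, we need both the cocores of the $k$-handles and the cores of the $(k+1)$-handles. These have complementary dimensions in $Q$, so they cross. The codimension one skeleton of $X$ can avoid the crossings. We then take the top cells one at a time. For each cell we push the cocores until the cell has a position that misses everything forbidden to it, and we leave it there (§4). The pushing creates new crossings, but this is harmless because the induction is on the cells. No analysis of the singularities of a homotopy is needed.

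The weighted handles of §3 are a form of Melikhov's lagging neighbourhoods [9, §4], which develop the sunny collapsing of Zeeman [15] and Hudson [7]. Ordering handles by index comes from Rourke [11] and from [1], [2]. Finger moves are also the key to codimension two in [2]; ours are produced by Stallings–Zeeman engulfing. We use none of the theorems of [1], [2], [9].

Maps are continuous unless said to be PL. Isotopies are ambient and compactly supported. We set $\dim\emptyset=-\infty$. In §§2–5, the letters $p:X\times I\to X$ and $\pi:Q\times I\to Q$ denote the projections. Pushing in along a collar, we assume that $Q$ has no boundary.

## 2. General position

**Definition.** Fix a family $\mathcal N$ of subsets of $\{1,\dots,r\}$ that contains $\emptyset$ and is closed under taking subsets. A *marked space* is a space $W$ with closed subsets $W_1,\dots,W_r$. It is a *marked polyhedron* if $W$ is a compact polyhedron and the $W_i$ are subpolyhedra. The *label* of a point $w$ is $\ell(w)=\{i\mid w\in W_i\}$. Subspaces and products with $I$ inherit markings. A map $W\to W'$ is *marked* if it sends each $W_i$ into $W_i'$.

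A map $f$ defined on $W$ is *admissible* if the union of the labels in each fibre of $f$ belongs to $\mathcal N$. Equivalently, $\bigcap_{i\in\Lambda}f(W_i)=\emptyset$ for all $\Lambda\notin\mathcal N$. We write $f\sim g$ if $f$ and $g$ are homotopic through admissible maps.

A marked map followed by an admissible map is admissible. An isotopy of $Q$ induces an admissible homotopy of any admissible map. For compact $W$ admissibility is an open condition, so small perturbations do not change the $\sim$-class.

We use three standard facts about a PL $m$-manifold $Q$ without boundary; see [12, Ch. 5], [6, Ch. IV, VII], [16]. A PL map of a compact polyhedron is *non-degenerate* if its fibres are finite.

**(G1)** Let $f:W\to Q$ be a map of a compact polyhedron that is PL on a subpolyhedron $W_0$. Let $B\subset W$ and $Z\subset Q$ be closed subpolyhedra. Then $f$ can be approximated rel $W_0$ by a PL map $g$ with
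$$\dim\big((B\setminus W_0)\cap g^{-1}Z\big)\le\dim(B\setminus W_0)+\dim Z-m.$$
If $\dim B\le m$ and $f|_{B\cap W_0}$ is non-degenerate, we can also make $g|_B$ non-degenerate, with its double points in $B\setminus W_0$ forming a set of dimension $\le2\dim B-m$. Finitely many pairs $(B,Z)$ can be treated at once.

**(G2)** Let $A,Z$ be disjoint closed subpolyhedra of $Q$. An arbitrarily small PL isotopy fixed on $Z$ achieves $\dim(A\cap B)\le\dim A+\dim B-m$ for finitely many given compact subpolyhedra $B$.

**(G3)** Suppose that a closed subpolyhedron $B\subset Q$ collapses to $B'$, and that a closed set $A$ misses $B'$. Then a PL isotopy fixed on $B'$ moves $A$ off $B$.

**Lemma 2.1.** *Let $X$ be a finite simplicial complex. Let $(A_k,C_k)$ be finitely many pairs of disjoint subpolyhedra of $X\times I$ such that, for each simplex $\sigma$,*
$$\dim\big(A_k\cap(\sigma\times I)\big)+\dim\big(C_k\cap(\sigma\times I)\big)<\dim\sigma.$$
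*Then there is a PL isotopy $\theta_t$ of $X\times I$, preserving all $\sigma\times I$, $\sigma\times0$ and $\sigma\times1$, such that $p\theta_1(A_k)\cap p\theta_1(C_k)=\emptyset$ for all $k$.*

*Proof.* Subdivide the product cell complex into simplices so that all $A_k,C_k$ are subcomplexes, and pass to the barycentric subdivision. Move each vertex slightly within its open product cell, and extend linearly. This gives an isotopy preserving the cells.

Open simplices $\alpha\subset A_k$ and $\beta\subset C_k$ can have intersecting projections only if they lie over the same open simplex $\sigma$. In that case $\alpha$ has a vertex $v$ over the interior of $\sigma$, and $v$ is not a vertex of $\beta$. If the projections meet, then $p(v)$ lies in the affine span of the projections of the other vertices of $\alpha$ and $\beta$. This span has dimension $\le\dim\alpha+\dim\beta<\dim\sigma$. Hence almost every move of the vertices works. ∎

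## 3. Lagging handles

In this section $m=n+2$, and $Y\subset Q\times I$ is a marked polyhedron of dimension $\le n+1$, all of whose labels belong to $\mathcal N$. We assume that $\pi|_Y$ is non-degenerate and that $Y^t=Y\cap(Q\times t)$ has dimension $\le n$ for $t=0,1$. Fix triangulations $K$ of $Y$ and $L$ of $Q$ such that $\pi|_Y$ is simplicial and $Y^0$, $Y^1$ and all $Y_i$ are subcomplexes.

**Definition.** Write $\sigma<\tau$ if $\sigma$ is a proper face of $\tau$. Write $\tau\prec\tau'$ if $\pi\tau=\pi\tau'$ and the interior of $\tau$ lies below that of $\tau'$. In that case each face of $\tau$ equals, or lies below, the corresponding face of $\tau'$.

Let $\mathcal P$ be the poset of simplices of $K$, with one more element $\infty$ that is greater than exactly the simplices of $Y^1$. The *rank* of a simplex is $-1$ if it lies in $Y^0$, and its dimension otherwise. The rank of $\infty$ is $n+2$. List $\mathcal P$ as $v_1,\dots,v_N=\infty$ by increasing rank, in such a way that the list extends both $<$ and $\prec$. Put $\omega(v_j)=2^{2^j}$. Then
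$$\frac{\omega(\tau')}{\omega(\tau)}>\frac{\omega(\sigma')}{\omega(\sigma)}\qquad\text{whenever }\ \tau\prec\tau',\ \ \sigma<\tau,\ \ \sigma'<\tau'. \tag{1}$$
Indeed, $\tau$ and $\sigma'$ both precede $\tau'$, so $\omega(\tau)\omega(\sigma')\le\omega(\tau')$.

Let $J$ be the order complex of $\mathcal P$. It is the barycentrically subdivided $Y$ together with a cone over $Y^1$ with vertex $\infty$. Extend $\pi$ and the marking to $J^\circ=J\setminus\{\infty\}$ by radial projection of the cone onto $Y^1$.

Replace the barycentric coordinates $c_v$ on $J$ by
$$s_v=\frac{\omega(v)c_v}{\max_w\omega(w)c_w}.$$
This identifies $J$ with the cubical complex of all functions $s:\mathcal P\to[0,1]$ that have maximum $1$ and are supported on a chain. Let $\operatorname{first}(s)$ and $\operatorname{last}(s)$ be the least and the greatest $j$ with $s_{v_j}=1$. Let $M_{\le k}(s)$ and $M_{\ge k}(s)$ be the maxima of $s$ over the elements of rank $\le k$ and $\ge k$. Define subsets of $J^\circ$ by
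$$B_\tau=\{s_\tau=1\},\qquad T_j=\{\operatorname{first}\le j\le\operatorname{last}\},\qquad S_k=\{M_{\le k}=M_{\ge k}=1\}.$$
We call $B_\tau$ the *handle* of $\tau$, and $S_k$ the *$k$-th level* ($0\le k\le n+1$).

The *root* of $s\in J^\circ$ is the least simplex in its support. The label of $s$ is contained in the label of the barycentre of its root. Call a map on a subset of $J^\circ$ *rooted* if points with equal images have equal roots. A rooted map is admissible.

**Lemma 3.1.** *There is a map $\psi:J^\circ\to Q$ that is rooted on each level $S_k$. It equals $\pi$ on $\{M_{\le-1}=1\}$, and it equals $h\pi$ on $\{s_\infty=1\}$, where $h$ is a homeomorphism isotopic to the identity.*

**Sublemma 3.2** (cf. [9, 4.2])**.** *The map $\pi$ is rooted on each $T_j$.*

*Proof.* Let $\pi(s)=\pi(s')$ with different roots. The simplices in the two supports form chains $\tau_0<\dots<\tau_l$ and $\tau_0'<\dots<\tau_l'$ with $\pi\tau_i=\pi\tau_i'$. Since $\tau_0\ne\tau_0'$, we may assume that $\tau_i\prec\tau_i'$ for all $i$. In particular $\tau_l\not\subset Y^1$, so $s_\infty=0$.

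The ratio $s'_{\tau_i'}/s_{\tau_i}$ is a constant multiple of $\omega(\tau_i')/\omega(\tau_i)$, so by (1) it increases strictly with $i$. Thus $s_{\tau_i}=1=s'_{\tau_j'}$ forces $i\le j$, and then $\tau_i\le\tau_j\prec\tau_j'$. It follows that $\operatorname{last}(s)<\operatorname{first}(s')$. ∎

**Sublemma 3.3.** *Let $\tau_1\prec\dots\prec\tau_b$ be all the simplices over a simplex $\rho$ of $L$. Let $O_\rho$ be the open star of the barycentre of $\rho$ in the barycentric subdivision of $L$. There are homeomorphisms $h_{\tau_1}=\mathrm{id},h_{\tau_2},\dots,h_{\tau_b}$ of $Q$, isotopic to the identity and supported in $O_\rho$, such that:*

*(a) if $\tau_i=v_j$, then $h_{\tau_i}$ fixes $\pi(T_{j-1}\cap T_j)$ pointwise;*

*(b) $h_{\tau_{l+1}}\cdots h_{\tau_i}\pi(B_{\tau_i})$ misses $\pi(B_{\tau_l})$ whenever $l<i$.*

*Proof.* Let $k=\dim\rho$. On $O_\rho$ use the barycentric coordinates divided by $c_\rho$. Write $x$ for those indexed by the proper faces of $\rho$, and $y$ for those indexed by its proper cofaces. They range over the open cones on $\partial\rho$ and on the link of $\rho$. So $O_\rho\cong\mathbb R^k\times\mathbb R^{m-k}$.

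If $\pi(s)\in O_\rho$, then $s_{\tau_l}>0$ for exactly one $l$. The nonzero coordinates of $\pi(s)$ are then
$$\frac{s_\sigma}{s_{\tau_l}}\cdot\frac{\omega(\tau_l)}{\omega(\sigma)}, \tag{2}$$
in position $\pi\sigma$, for the other simplices $\sigma$ in the support of $s$. Put
$$D_i=\{x\mid x_{\pi\sigma}\le\omega(\tau_i)/\omega(\sigma)\text{ for all }\sigma<\tau_i\},$$
$$V_i=\{y\mid y_{\pi\sigma}<\omega(\tau_l)/\omega(\sigma)\text{ for all }l<i\text{ and all simplices }\sigma>\tau_l\}.$$
Define $D_i^\circ$ like $D_i$, with strict inequalities. By (1), $D_{i-1}\subset D_i^\circ$. Clearly $V_{i+1}\subset V_i$. Reparametrizing each coordinate shows that $V_i\cong\mathbb R^{m-k}$.

Let $C$ be the closed set of those $y$ whose coordinates at all $m$-simplices vanish. Since $k<m$, the set $V_i\setminus C$ is nonempty. We claim that
$$\pi(B_{\tau_i})\subset D_i\times(V_i\cap C).$$
The conditions involving $D_i$ and $C$ follow from (2) and from $\dim Y<m$. For $V_i$, let $\sigma'>\tau_i$ and $\sigma>\tau_l$ have the same projection, with $l<i$. Then $\sigma\prec\sigma'$, and (1) gives $\omega(\tau_i)/\omega(\sigma')<\omega(\tau_l)/\omega(\sigma)$, as required.

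Next, $\pi(T_{j-1}\cap T_j)$ misses $D_i^\circ\times V_i$ when $v_j=\tau_i$. To see this, take $s\in T_{j-1}\cap T_j$ with $s_{\tau_l}>0$.

- If $l\ge i$, some element preceding $\tau_i$ has coordinate $1$. It must be a proper face of $\tau_l$, so (2) gives $x\notin D_l^\circ\supset D_i^\circ$.
- If $l<i$, some element following $\tau_l$ has coordinate $1$. It is not $\infty$, because $\tau_l\not\subset Y^1$. So it is a proper coface of $\tau_l$, and (2) gives $y\notin V_i$.

We construct $h_{\tau_i}$, supported in $D_i^\circ\times V_i$, for $i=b,b-1,\dots,2$; then (a) is automatic. Put $Z_b=\pi(B_{\tau_b})$, and for $i<b$ put $Z_i=\pi(B_{\tau_i})\cup h_{\tau_{i+1}}(Z_{i+1})$. This is a compact subset of $\mathbb R^k\times V_i$. Choose an isotopy $\eta_t$ of $V_i$ that moves the projection of $Z_i$ off $C$. Choose $\beta:\mathbb R^k\to I$, compactly supported in $D_i^\circ$ and equal to $1$ on $D_{i-1}$. Set
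$$h_{\tau_i}(x,y)=(x,\eta_{\beta(x)}(y)).$$
Then $h_{\tau_i}(Z_i)$ misses $D_{i-1}\times C\supset\pi(B_{\tau_{i-1}})$, which gives (b). ∎

*Proof of Lemma 3.1.* Put $h_\infty=\mathrm{id}$, and define $\psi=h_{v_1}\cdots h_{v_j}\pi$ on $T_j$. By 3.3(a) these formulas agree on overlaps. Each simplex of $Y^0$ is the lowest one over its projection, so its homeomorphism is the identity. Hence $\psi$ has the stated form at both ends.

Let $s,s'\in S_k$ have the same image. If they lie in a common $T_j$, their roots coincide by 3.2. Otherwise we may assume that $l=\operatorname{last}(s)$ is less than $j=\operatorname{first}(s')$. Then $v_l,\dots,v_j$ all have rank $k$, and
$$\pi(s)=h_{v_{l+1}}\cdots h_{v_j}\pi(s'),\qquad s\in B_{v_l},\quad s'\in B_{v_j}.$$
The sets $O_\rho$ of distinct $k$-simplices are disjoint. So $v_l$ and $v_j$ lie over the same simplex, and we contradict 3.3(b). ∎

## 4. Finger moves

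In this section $m\ge3$, and $a,d\ge1$ are integers with $a+d=m$.

**Definition.** An *$(a,d)$-triad* is a marked polyhedron $W$ that is the union of subpolyhedra $W^-$ and $W^+$ such that, with $W^0=W^-\cap W^+$,
$$\dim W^0\le m-2,\qquad\dim(W^-\setminus W^0)\le a,\qquad\dim(W^+\setminus W^0)\le d.$$
A map $W\to Q$ is *semi-admissible* if it is admissible on $W^-$ and on $W^+$.

**Lemma 4.1.** *Let $W$ be an $(a,d)$-triad and $\psi:W\to Q$ a semi-admissible map. Let $X$ be a marked polyhedron of dimension $\le m-2$. Let $G_t:X\to W$ be a marked homotopy with $G_0(X)\subset W^-$ and $G_1(X)\subset W^+$. Then $\psi G_0\sim\psi G_1$.*

Reversing time interchanges $a$ and $d$. We may therefore assume that $d\le a$, so that $d\le m-2$. Below, $e$ is an $(m-2)$-ball.

**Sublemma 4.2.** *Let $Q'$ be a PL $m$-manifold without boundary. Let $A,D,Z$ be closed subpolyhedra of dimensions at most $a,d,m-2$, with $Z\cap(A\cup D)=\emptyset$. Let $u:e\times I\to Q'$ be a homotopy, stationary and PL on $\partial e$, with*
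$$u_t(\partial e)\subset Z,\qquad u_0(e)\cap A=\emptyset,\qquad u_1(e)\cap D=\emptyset.$$
*Then there are an isotopy $h_t$ fixed on $Z$ and a PL map $\varphi:e\to Q'$ such that $\varphi$ is homotopic rel $\partial e$ to $h_1u_0$ in $Q'\setminus h_1(A)$, and to $u_1$ in $Q'\setminus D$.*

*Proof.* Small perturbations of $u$ rel $\partial e\times I$ do not affect the conclusion. For $B\subset e\times I$, let $B^\downarrow$ be the set of points lying at or vertically below a point of $B$. For a subpolyhedron $B$ this is a subpolyhedron of dimension $\le\dim B+1$. Put $R=u^{-1}(D)$ and $\Sigma=R^\downarrow$. Our aim is to move $A$ off $u(\Sigma)$.

*Step 1.* Choose a ball $e'\subset\operatorname{Int}e$ with $R\subset\operatorname{Int}e'\times[0,1)$. By (G1), we may assume that $u$ is PL and is non-degenerate on $e'\times I$. We may also assume that the closure $S$ of the double point set of $u|_{e'\times I}$ has dimension $\le m-2$. Composing $u$ with a small isotopy fixed on $Z$, put $u(e'\times I)$, $u(S)$ and $u_0(e)$ in general position with $D$.

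The polyhedron $Z'=Z\cup u_0(e)$ misses $A$ and has dimension $\le m-2$. All later isotopies will fix it. With $R_1=R\cap(S\cup u^{-1}Z')$ we have
$$\dim R\le d-1,\qquad\dim\Sigma\le d,\qquad\dim R_1\le d-2.$$

*Step 2.* Since $\dim R_1^\downarrow\le d-1$, we can move $A$ off $u(R_1^\downarrow)$ by (G2). Choose a compact polyhedral neighbourhood $V$ of $R_1$ with $V=V^\downarrow$ and $u(V)\cap A=\emptyset$. Then choose a compact polyhedral neighbourhood $R^*\subset e'\times I$ of $R$ so small that
$$R^*\cap(S\cup u^{-1}Z')\subset V. \tag{3}$$

*Step 3.* Apply (G1) to $\Sigma$ and $Z'$, perturbing $u$ rel $R^*\cup e\times0\cup\partial e\times I$. Take the perturbation so small that $u^{-1}(D)=R$ and $u(V)\cap A=\emptyset$ still hold. Now $u|_\Sigma$ is non-degenerate. Let $\Delta_0$ be the set of points $z\in\Sigma\setminus(R^*\cup e\times0)$ with $u(z)\in Z'\cup u(\Sigma\setminus\{z\})$. Then
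$$\dim\Delta_0\le\max(d-2,\,2d-m)=d-2.$$
The closure $\Delta$ of $\Sigma\cap u^{-1}u(\Delta_0)$ also has dimension $\le d-2$. Move $A$ slightly, keeping it off $u(V)$, so that it misses $u(\Delta^\downarrow)$.

*Step 4.* Put $\Sigma'=\Sigma\cap(V\cup\Delta^\downarrow\cup e\times0)$. Then $A$ misses $Z'\cup u(\Sigma')$. Every $z\in\Sigma\setminus\Sigma'$ satisfies
$$u(z)\notin Z'\cup u(\Sigma\setminus\{z\}). \tag{4}$$
For $z\notin R^*$ this holds because $z\notin\Delta_0$. For $z\in R^*$, condition (3) shows that $u(z)\notin Z'$ and that no other point of $R^*\cup e\times0$ has the same image. Any remaining point of $\Sigma$ with that image would lie in $\Delta_0$, forcing $z\in\Delta$.

Both $\Sigma$ and $\Sigma'$ are closed under moving down, and $\Sigma'\supset\Sigma\cap(e\times0)$. Hence $\Sigma$ collapses to $\Sigma'$: make the projection to $e$ simplicial and collapse downwards, taking the simplices of $e$ in order of decreasing dimension. By (4), $Z'\cup u(\Sigma)$ collapses to $Z'\cup u(\Sigma')$. So (G3) moves $A$ off $u(\Sigma)$. Let $h_t$ be the concatenation of the isotopies applied to $A$.

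*Step 5.* The compact set $u^{-1}(h_1A)$ misses $\Sigma\cup e\times0$, which is closed under moving down. So there is a PL function $\chi:e\to(0,1)$ whose graph lies strictly above $\Sigma$ and strictly below $u^{-1}(h_1A)$. Put $\varphi(x)=u(x,\chi(x))$. The parts of $u$ below and above the graph give the two homotopies, since $h_1u_0=u_0$. ∎

**Sublemma 4.3.** *Let $\psi:W\to Q$ be semi-admissible and PL on $W^0$. Give all points of $e$ the same label $\Lambda$. Let $G_t:e\to W$ be a marked homotopy, stationary and PL on $\partial e$, with $G_0(e)\subset W^-$ and $G_1(e)\subset W^+$. Then there are a map $\psi':W\to Q$ and a PL map $\varphi:e\to Q$ such that*
$$\psi'\sqcup\varphi\sim\psi\sqcup\psi G_0\ \text{ on }W^-\sqcup e,\qquad\psi'\sqcup\varphi\sim\psi\sqcup\psi G_1\ \text{ on }W^+\sqcup e,$$
*in both cases rel $W^0\sqcup\partial e$.*

*Proof.* Put $Z=\psi(W^0)$. By (G1) rel $W^0$, first make $\psi$ PL with $\dim\big(\psi(W^-\setminus W^0)\cap Z\big)\le a-2$. Then move $\psi(W^+\setminus W^0)$ off the closure of this set. Thus
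$$Z\cap\psi(W^-\setminus W^0)\cap\psi(W^+\setminus W^0)=\emptyset. \tag{5}$$

Let $\ell^\pm(q)$ be the union of the labels in $W^\pm\cap\psi^{-1}(q)$. Define the *forbidden sets*
$$E^\pm=\{q\in Q\mid\Lambda\cup\ell^\pm(q)\notin\mathcal N\}.$$
Since $\Lambda\in\mathcal N$, the set $E^\pm$ is a compact subpolyhedron of $\psi(W^\pm)$. For $f:e\to Q$, the map $\psi\sqcup f$ is admissible on $W^\pm\sqcup e$ exactly when $f$ misses $E^\pm$. If $G_t(x)\in W^\pm$, then $\psi G_t(x)\notin E^\pm$.

We claim that $u=\psi G$ misses $E^0=Z\cap(E^-\cup E^+)$. Suppose that $q=\psi G_t(x)\in E^0$ with, say, $G_t(x)\in W^-$. Then $q\notin E^-$, so $q\in E^+$. Hence $G_t(x)\notin W^+$, and so $q\in\psi(W^-\setminus W^0)$. Also $\ell^+(q)\not\subset\ell^-(q)$, so $q\in\psi(W^+\setminus W^0)$. This contradicts (5).

Apply 4.2 in $Q'=Q\setminus E^0$ to the closed subpolyhedra $A=E^-\setminus Z$, $D=E^+\setminus Z$ and $Z\cap Q'$. Extend $h_t$ to $Q$ by the identity. Put $\psi'=h_1\psi$ on $W^-$ and $\psi'=\psi$ on $W^+$.

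On $W^-\sqcup e$, the required homotopy is $h_t\circ(\psi\sqcup u_0)$, followed by the homotopy from $h_1u_0$ to $\varphi$, which misses $h_1(E^-)$. On $W^+\sqcup e$, use the homotopy from $u_1$ to $\varphi$, which misses $E^+$. ∎

*Proof of Lemma 4.1.* Triangulate $X$ and $W$ so that all the given subpolyhedra are subcomplexes. Let $X'$ be the $(m-3)$-skeleton of $X$.

*Step 1. We may assume that $\psi$ is PL, and that $W^-\setminus W^0$ and $W^+\setminus W^0$ consist of open $a$-simplices and open $d$-simplices respectively.*

Let $P^-$ be the $(a-1)$-skeleton of $W^-$, and $P^+$ the $(d-1)$-skeleton of $W^+$. By (G1) we can arrange that $\psi$ is PL and that
$$\psi(P^+\setminus W^0)\cap\psi(W^-\setminus W^0)=\emptyset=\psi(W^+\setminus W^0)\cap\psi(P^-).$$
Then each fibre of $\psi$ restricted to $W^\pm\cup P^\mp$ lies entirely in $W^-$ or entirely in $W^+$. So we can replace $W^\pm$ by $W^\pm\cup P^\mp$. The new $W^0$ still has dimension $\le m-2$.

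*Step 2. We may assume that $G$ is stationary and PL on $X'$.*

This is the usual argument for homotopy excision. By simplicial approximation, make $G$ simplicial on a subdivision of $X\times I$. Let $C^\pm$ be the set of barycentres of the simplices of $W^\pm\setminus W^0$. Over a simplex $\sigma$ of $X'$, the preimages of $C^-$ and $C^+$ have dimensions at most $\dim\sigma+1-a$ and $\dim\sigma+1-d$. The sum of these numbers is less than $\dim\sigma$. By 2.1 we may assume that the parts of these preimages in $X'\times I$ have disjoint projections to $X'$.

Choose a PL function $\chi:X'\to I$ equal to $1$ on the first projection and to $0$ on the second. For $x\in X'$, the point $G_t(x)$ avoids $C^+$ when $t\le\chi(x)$, and it avoids $C^-$ when $t\ge\chi(x)$. Compose $G$ with a PL map that expands small neighbourhoods of the points of $C^\pm$ over their simplices. Now $G_t(x)\in W^-$ for $t\le\chi(x)$, and $G_t(x)\in W^+$ for $t\ge\chi(x)$.

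Deform $G|_{X'\times I}$ to the stationary homotopy $x\mapsto G_{\chi(x)}(x)$ by sliding $t$ to $\chi(x)$. This keeps $X'\times0$ in $W^-$ and $X'\times1$ in $W^+$. For each remaining simplex $\sigma$, extend the deformation over $\sigma\times0$ within $W^-$, then over $\sigma\times1$ within $W^+$, and then over $\sigma\times I$. At each stage stay in those $W_i$ for which $\sigma\subset X_i$.

Each of these changes alters $G_0$ by a marked homotopy in $W^-$, and $G_1$ by a marked homotopy in $W^+$. So the classes of $\psi G_0$ and $\psi G_1$ are unchanged.

*Step 3.* Let $e_1,\dots,e_l$ be the $(m-2)$-simplices of $X$, each given the label of its interior. Apply 4.3 to $e_1$, obtaining $\psi_1$ and $\varphi_1$. Add a disjoint copy of $e_1$ to $W^0$, and map it by $\varphi_1$. We again have an $(a,d)$-triad with a semi-admissible map that is PL on $W^0$. Repeat with $e_2,\dots,e_l$.

At stage $j$, consider the two maps $X\to Q$ that equal $\varphi_i$ on $e_i$ for $i\le j$, and equal $\psi_jG_0$, respectively $\psi_jG_1$, elsewhere. The homotopies of 4.3 are fixed on $W^0\sqcup\partial e_j$, so they induce homotopies between these maps at consecutive stages. The induced homotopies are admissible, because each point of $X$ follows a point of $W^\pm\sqcup e_j$ whose label contains its own. At stage $0$ the two maps are $\psi G_0$ and $\psi G_1$. At stage $l$ they coincide. ∎

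## 5. Proofs of 1.1 and 1.3

*Proof of Theorem 1.3.* Let $\mathcal N$ consist of $\emptyset$ and all $\Lambda$ with $\bigcap_{i\in\Lambda}F(X_i\times I)\ne\emptyset$. Then $F$ is admissible, and we must show that $f_0\sim f_1$.

*Reductions.* Take a finite open cover of $X$ of small mesh whose nerve $X^*$ has dimension $\le m-2$. Let $\kappa:X\to X^*$ be a canonical map. Mark $X^*$ by the least subcomplexes containing the sets $\kappa(X_i)$. Embed $Q$ as a neighbourhood retract in a Euclidean space. On each vertex of $X^*$ use the track $t\mapsto F(x,t)$ of a point $x$ of the corresponding open set. Extend linearly and retract to $Q\times I$.

If the mesh is small, this gives an admissible concordance $F^*$ with $F^*\circ(\kappa\times\mathrm{id})$ close to $F$. As $\kappa$ is marked, it suffices to treat $F^*$. So we may assume that $X$ is a marked polyhedron. Triangulate it with the $X_i$ as subcomplexes.

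If $m\le2$, then $X$ is finite, and a generic homotopy is injective for $0<t<1$, hence admissible. So let $m\ge3$ and put $n=m-2$. Perturb $F$, including its ends, so that it is PL, $\pi F$ is non-degenerate, and $F^{-1}(Q\times t)=X\times t$ for $t=0,1$. Apply §3 to $Y=F(X\times I)$, marked by $Y_i=F(X_i\times I)$. Choose $K$ so that every $F(\sigma\times I)$ is a subcomplex.

*Mapping $X$ into the levels.* For $0\le k\le n+1$, let $A_k$ be the $F$-preimage of the $(k-1)$-skeleton of $K$. Let $C_k$ be the $F$-preimage of the subcomplex of the barycentric subdivision spanned by the barycentres of simplices of rank $>k$. These two sets are disjoint, and $C_k$ misses $X\times0$. Since $F$ is non-degenerate,
$$\dim A_k\le k-1,\qquad\dim\big(C_k\cap(\sigma\times I)\big)\le\dim\sigma-k.$$
By 2.1 we may reparametrize $F$ so that $p(A_k)\cap p(C_k)=\emptyset$ for all $k$. This changes $f_0$ and $f_1$ by admissible homotopies.

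Extend $F$ to $X\times[0,2]\to J$ by coning $X\times1$ to $\infty$. Then $M_{\ge k}\circ F$ vanishes only on $X\times0\cup A_k$. Likewise $M_{\le k}\circ F$ vanishes only on $C_k$, on a subset of $p(C_k)\times[1,2]$, and on $X\times2$.

Choose $\chi_k:X\to(0,2)$ that exceeds $1$ on $p(A_k)$ and whose graph lies below $C_k$. Since $A_0=C_{n+1}=\emptyset$, we can take $\chi_0$ to be a constant close to $0$ and $\chi_{n+1}$ a constant close to $2$. Then $M_{\ge k}\circ F>0$ on and above the graph of $\chi_k$, and $M_{\le k}\circ F>0$ on and below it. Put
$$\gamma_k(x)=F(x,\chi_k(x)),\qquad U_{k,l}=\{M_{\ge k}>0,\ M_{\le l}>0\}.$$
The marked map $\gamma_k$ takes values in $U_{k,k}$. Linear interpolation between $\chi_k$ and $\chi_{k+1}$ gives a marked homotopy from $\gamma_k$ to $\gamma_{k+1}$ in $U_{k,k+1}$.

For $s\in U_{k,l}$ put $\lambda=\min(M_{\ge k}(s),M_{\le l}(s))$, and increase each $s_v$ linearly to $\min(1,s_v/\lambda)$. This preserves supports. It deformation retracts $U_{k,k}$ onto $S_k$, and $U_{k,k+1}$ onto $S_k\cup S_{k+1}$. We obtain marked maps $g_k:X\to S_k$, with $g_k$ and $g_{k+1}$ joined by a marked homotopy in $S_k\cup S_{k+1}$.

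*The ends.* The homotopies from $F|_{X\times0}$ to $\gamma_0$, and from $\gamma_0$ to $g_0$, stay in $\{M_{\le-1}=1\}$. On this set $\psi=\pi$ is rooted, because all roots lie in $Y^0$, which $\pi$ embeds. Hence $f_0\sim\psi g_0$.

Similarly, the homotopy from $\gamma_{n+1}$ to $g_{n+1}$ stays in $\{s_\infty=1\}=T_N$, where $\psi=h\pi$ is rooted. Since $\pi\gamma_{n+1}=f_1$, we get $\psi g_{n+1}\sim hf_1\sim f_1$.

*From one level to the next.* Fix $k$ with $0\le k\le n$, and put
$$W^0=S_k\cap S_{k+1}=\{M_{\le k}=M_{\ge k+1}=1\}.$$
The level $S_k$ is the union of $W^0$ and the pairwise disjoint handles of rank $k$. The level $S_{k+1}$ is the union of $W^0$ and the pairwise disjoint handles of rank $k+1$.

Write a point of $B_\tau$ as $(x,y)$, where $x$ and $y$ list its coordinates $s_v$ for $v<\tau$ and for $v>\tau$. Use the maximum norm. A handle of rank $k$ meets $W^0$ in $\{|y|=1\}$, and it deformation retracts onto $\{|y|=1\}\cup\{x=0\}$. To see this, rescale $x$ and $y$ according to the projection of the unit square in the $(|x|,|y|)$-plane from the point $(2,0)$. Symmetrically, a handle of rank $k+1$ meets $W^0$ in $\{|x|=1\}$ and deformation retracts onto $\{|x|=1\}\cup\{y=0\}$. These deformations do not enlarge supports, so they are marked.

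Let $W^-$ be the union of $W^0$ and the *cocores* $\{x=0\}$ of rank $k$. Let $W^+$ be the union of $W^0$ and the *cores* $\{y=0\}$ of rank $k+1$. A chain in $\mathcal P$ has at most $n+2$ elements. At most $n+1-k$ of them are greater than a given $k$-simplex, and at most $k+1$ are less than a given $(k+1)$-simplex. Since two coordinates equal $1$ at each point of $W^0$, we get
$$\dim W^0\le n,\qquad\dim(W^-\setminus W^0)\le n+1-k,\qquad\dim(W^+\setminus W^0)\le k+1.$$
So $W=W^-\cup W^+$ is an $(n+1-k,\,k+1)$-triad, and $\psi$ is semi-admissible on it by 3.1. Retract the homotopy from $g_k$ to $g_{k+1}$ into $W$. The retraction moves $g_k$ within $S_k$ and $g_{k+1}$ within $S_{k+1}$. Hence Lemma 4.1 gives $\psi g_k\sim\psi g_{k+1}$.

Altogether, $f_0\sim\psi g_0\sim\dots\sim\psi g_{n+1}\sim f_1$. ∎

*Proof of Theorem 1.1.* Apply 1.3 to a link concordance, and consider the two-element sets $\Lambda$. ∎

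## 6. Proof of 1.2

Put $S=S^{m-2}$ and $T=S\times S^1$, and let $p$ now be an odd prime. Let $\mathrm{Dih}_p$ be the group of maps $z\mapsto\pm z+b$ of $\mathbb Z/p$. A knot is *$p$-colourable* if its group maps onto $\mathrm{Dih}_p$. We show that a hypersurface surrounding a knot preserves this property during a link homotopy, although the knot may cross itself.

**Definition.** Let $(g,k):T\sqcup S\to S^m$ be a smooth link map. Put $\Omega=S^m\setminus k(S)$, and let $U$ be the component of $S^m\setminus g(T)$ that contains $k(S)$. Since $k$ has codimension two, $U\setminus k(S)$ is connected. Let $\mathcal L_k$ be the local system on $\Omega$ with fibre $\mathbb Z/p$, on which a loop acts by $\pm1$ according to the parity of its linking number with $k$.

A *$p$-colouring* of $(g,k)$ consists of an $\mathcal L_k$-torsor $E\to\Omega$ (in particular a $p$-sheeted covering), a lift $\tilde g:T\to E$ of $g$, and a function $w:E\setminus\tilde g(T)\to\mathbb Z/2$, such that:

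1. the increment of $w$ along any path with ends off $\tilde g(T)$ is the mod $2$ intersection number of the path with $\tilde g$;
2. over $U\setminus k(S)$, the set $\{w=1\}$ is the image of a section $\zeta$;
3. $\zeta$ does not extend to a section over $\Omega$.

By condition 1, $w$ is locally constant. Since $U\setminus k(S)$ is connected, conditions 2 and 3 depend on $w$ only over an arbitrarily small neighbourhood of $k(S)$.

**Lemma 6.1.** *For smooth link maps, the existence of a $p$-colouring is a link homotopy invariant.*

*Proof.* Approximate a link homotopy by a smooth one and subdivide it. This reduces us to the case where only one component moves.

If $g$ moves, lift its homotopy to $E$, and change $w$ by the mod $2$ local degree of the lifted homotopy. This preserves condition 1 and does not change $w$ near $k(S)$.

Suppose that $k$ moves to $k'$, and let $C\subset U$ be the image of the homotopy. Over $S^m\setminus C$ we have $\mathcal L_k\cong\mathcal L_{k'}$; fix such an isomorphism. The section $\zeta$ identifies $E$ with $\mathcal L_k$ over $U\setminus k(S)$. So we can glue $E|_{S^m\setminus C}$ to $\mathcal L_{k'}|_{U\setminus k'(S)}$ over $U\setminus C$. The result is an $\mathcal L_{k'}$-torsor $E'$ over $S^m\setminus k'(S)$.

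Keep the lift $\tilde g$. Define $w'$ to be $w$ on the first piece, and the indicator function of the zero section on the second. Condition 1 holds because it can be checked on each piece, and condition 2 is clear. A global section of $E'$ extending the zero section would restrict to a section of $E$ over $S^m\setminus C$ that agrees with $\zeta$ over $U\setminus C$. This is excluded by condition 3 for $E$. ∎

**Lemma 6.2.** *Let $\nu:S\times D^2\to S^m$ be a smooth embedding, and put $g=\nu|_{S\times\partial D^2}$ and $k=\nu|_{S\times0}$. Then $(g,k)$ has a $p$-colouring if and only if the knot $k(S)$ is $p$-colourable.*

*Proof.* Here $U$ is the open tube around the knot. An epimorphism $\pi_1\Omega\to\mathrm{Dih}_p$ defines a connected covering $E$ with fibre $\mathbb Z/p$. Since $H_1\Omega=\mathbb Z$, the linear part of its monodromy is the parity of the linking number. So $E$ is an $\mathcal L_k$-torsor, and the meridian acts by a reflection.

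The meridian is central in the fundamental group of $\overline U\setminus k(S)$, and the centralizer of a reflection has order $2$. Hence there is a section $\zeta$ over $\overline U\setminus k(S)$. Put $\tilde g=\zeta g$, and let $w$ be the indicator function of $\zeta(U\setminus k(S))$. Conditions 1 and 2 are clear, and condition 3 holds because $E$ is connected.

Conversely, given a $p$-colouring, the monodromy group of $E$ is a subgroup of $\mathrm{Dih}_p$ containing the reflection given by the meridian. If the subgroup were proper, it would be generated by this reflection, and then $\zeta$ would extend. ∎

*Proof of Theorem 1.2.* Spin the $(2,p)$ torus knot $m-3$ times. Let $K_p\subset S^m$ be the connected sum of the result with its reversed mirror image. Then $K_p$ is smoothly slice. Spinning does not change the knot group, so $K_p$ has the group of a classical knot of determinant $p^2$. Thus, for an odd prime $q$, the knot $K_p$ is $q$-colourable if and only if $q=p$.

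Take a smooth embedded concordance from the standard unknot to $K_p$. Extend a fixed trivialized tube around the unknot to a tube around the concordance, and let $\nu_p:S\times D^2\to S^m$ be its other end. The restrictions of the embeddings $\nu_p$ to any fixed submanifold of $S\times D^2$ are pairwise concordant by smooth embeddings.

By 6.1 and 6.2, their restrictions to $S\times(\partial D^2\sqcup0)$ are pairwise not link homotopic. This proves the second assertion.

For the first, restrict to $S\times(\partial D^2\sqcup\frac12\partial D^2)$. A link homotopy between two of these embeddings would restrict to one on $S\times(\partial D^2\sqcup\{z\})$, where $z\in\frac12\partial D^2$. Sliding $z$ radially to $0$ would then contradict the second assertion. ∎

## References

[1] A. Bartels, P. Teichner, *All two dimensional links are null homotopic*, Geom. Topol. **3** (1999), 235–252.

[2] M. Borodzik, M. Powell, P. Teichner, *Link concordance implies link homotopy*, arXiv:2503.04348.

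[3] R. Fenn, P. Taylor, *Introducing doodles*, Lecture Notes in Math. **722**, Springer, 1979, 37–43.

[4] C. H. Giffen, *Link concordance implies link homotopy*, Math. Scand. **45** (1979), 243–254.

[5] D. L. Goldsmith, *Concordance implies homotopy for classical links in $M^3$*, Comment. Math. Helv. **54** (1979), 347–355.

[6] J. F. P. Hudson, *Piecewise Linear Topology*, Benjamin, 1969.

[7] J. F. P. Hudson, *Concordance, isotopy, and diffeotopy*, Ann. of Math. **91** (1970), 425–448.

[8] X.-S. Lin, *On equivalence relations of links in 3-manifolds*, preprint, 1985 (as cited in [9]).

[9] S. Melikhov, *Singular link concordance implies link homotopy in codimension $\ge3$*, arXiv:1810.08299.

[10] J. Milnor, *Link groups*, Ann. of Math. **59** (1954), 177–195.

[11] C. P. Rourke, *Embedded handle theory, concordance and isotopy*, Topology of Manifolds, Markham, 1970, 431–438.

[12] C. P. Rourke, B. J. Sanderson, *Introduction to Piecewise-Linear Topology*, Springer, 1972.

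[13] R. F. Sayakhova, *Singular links of type $(1,1,m)$ in $S^3$, $m>1$*, preprint (as cited in [9]).

[14] K. Taniyama, *Cobordism, homotopy and homology of graphs in $\mathbb R^3$*, Topology **33** (1994), 509–523.

[15] E. C. Zeeman, *Unknotting combinatorial balls*, Ann. of Math. **78** (1963), 501–526.

[16] E. C. Zeeman, *Seminar on Combinatorial Topology*, IHÉS notes, 1963–66.
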